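\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,enumitem}
\usepackage[authoryear,round]{natbib}
\usepackage{hyperref}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\Ball}{\mathbb B}
\newcommand{\cG}{\mathcal G}
\newcommand{\cR}{\mathcal R}
\newcommand{\sN}{\mathsf N}
\newcommand{\sH}{\mathsf H}
\newcommand{\sJ}{\mathsf J}
\newcommand{\norm}[1]{\lVert #1\rVert}

\title{A Tight $\Omega(\kappa_y^{11}\epsilon^{-6})$ Lower Bound for Stochastic
NC-SC Bilevel Optimization in Fixed Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

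\begin{document}
\maketitle

\begin{abstract}
We determine, up to a constant factor, how many stochastic gradients are needed to find an $\epsilon$-stationary point of a smooth nonconvex-strongly-convex bilevel problem in any sufficiently large fixed dimension. Let $\Delta$ be the initial gap, $\sigma^2$ the variance and $\kappa_y$ the lower-level condition number, with smoothness constants of order one. Every adaptive randomized algorithm needs
$\Omega(\Delta\kappa_y^3\epsilon^{-2}\max\{1,\sigma^2\kappa_y^8\epsilon^{-4}\})$
queries, already with $51$ upper-level and $53$ lower-level variables. A finite-difference method attains this bound in every fixed dimension. Earlier $\epsilon^{-6}$ lower bounds need a dimension that grows with the accuracy, and the strongest of them loses a power of $\log\kappa_y$. Our construction also shows that, for unconstrained smooth nonconvex minimization, gradient descent is optimal in every dimension $d\ge10$ and stochastic gradient descent in every dimension $d\ge18$.
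\end{abstract}

\section{Introduction}

A bilevel problem minimizes an objective that depends on the solution of a second optimization problem:
\begin{equation}\label{eq:bilevel}
\min_{x\in\R^{d_x}}\Phi(x):=f(x,y^*(x)),\qquad
y^*(x):=\arg\min_{y\in\R^{d_y}}g(x,y).
\end{equation}
In the nonconvex-strongly-convex (NC-SC) setting, $g(x,\cdot)$ is strongly convex and $\Phi$ may be nonconvex. With access only to noisy gradients of $f$ and $g$, an $\epsilon$-stationary point can be found in $\widetilde O(\kappa^{11}\epsilon^{-6})$ queries, where $\kappa$ is the condition number \citep{CMZ}.

\citet{GWY} showed that the exponent of $\epsilon$ cannot be improved. Their lower bound is
$\Omega(\Delta\kappa^2\epsilon^{-2}\max\{1,\sigma^2\kappa^6\epsilon^{-4}\})$,
in a dimension larger than the number of queries. They left two problems open: the optimal power of $\kappa$, and lower bounds in a fixed dimension. \citet{Zhang26} settled the first up to logarithms, by proving $\Omega(\kappa^{11}\epsilon^{-6}/\log^q\kappa)$ for a constant $q$, again in growing dimension.

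The second problem needs a different kind of instance. These constructions hide each step of the algorithm in a new direction, and a fixed dimension has only a few directions. Low dimension can also really help: in the plane, stationary points of a smooth function can be found with $O(1/\epsilon)$ exact queries, against $\epsilon^{-2}$ for gradient descent \citep{HZ}. We therefore ask:
\[
\textit{Is the rate $\kappa^{11}\epsilon^{-6}$ necessary when the dimension is an absolute constant?}
\]
It is, and no logarithm is lost. For all fixed $d_x\ge51$ and $d_y\ge53$ we prove that the complexity is
\[
\Theta\!\left(\frac{\Delta\kappa^3}{\epsilon^2}\max\Bigl\{1,\frac{\sigma^2\kappa^8}{\epsilon^4}\Bigr\}\right)
\]
for every $\kappa\ge2$, every $\sigma\ge0$ and every $\epsilon\le c\min\{1,\sqrt\Delta\}$. We also obtain the sharp dependence on the Lipschitz constant $\rho$ of the lower-level Hessian, for $\rho\ge1/\kappa$.

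The hard objective contains a long hidden valley. One valley is not enough. Smoothness forces a valley of depth $T$ to have width about $\sqrt T$, so it can be followed with long steps. We interrupt it at regular intervals by a wide flat room with a hidden exit. A shallower, narrower valley leads to that exit, and it is interrupted in the same way. The scales grow doubly exponentially, so the losses at the different levels are summable.

We then place one term per level in the bilevel problem. Each fine level enters $g$ through its own cutoff, centered on the response generated by the coarser levels. This gives $\Phi$ curvature of order $\kappa^3$, while the finest level changes $\nabla g$ by only $O(\epsilon^2/\kappa^4)$. There are $\kappa^3\Delta\epsilon^{-2}$ steps to make, and the noise hides each for about $\sigma^2\kappa^8\epsilon^{-4}$ queries.

\begin{table}[t]
\centering
\caption{Stochastic first-order complexity of NC-SC bilevel optimization when $\Delta$, $\sigma$ and the smoothness constants have order one.}
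\smallskip
\begin{tabular}{llll}
\toprule
Reference & Type & Dimension & Oracle complexity\\
\midrule
\citet{CMZ} & upper & any & $\widetilde O(\kappa^{11}\epsilon^{-6})$\\
\citet{CYHY} & upper, warm start & any & $O(\kappa^{11}\epsilon^{-6})$\\
\midrule
\citet{CJZ} & lower & growing & $\Omega(\kappa^{9/2}\epsilon^{-4})$\\
\citet{GWY} & lower & growing & $\Omega(\kappa^{8}\epsilon^{-6})$\\
\citet{Zhang26} & lower & growing & $\Omega(\kappa^{11}\epsilon^{-6}/\log^q\kappa)$\\
\textbf{This work} & lower & $d_x=51$, $d_y=53$ & $\Omega(\kappa^{11}\epsilon^{-6})$\\
\bottomrule
\end{tabular}
\end{table}

\section{Related Work}

\paragraph{Bilevel optimization.}
Early nonasymptotic analyses used Hessian-vector products \citep{GW}. \citet{Kwon23} gave a stochastic method that uses gradients alone, and \citet{CMZ} improved its rate to $\widetilde O(\kappa^{11}\epsilon^{-6})$. \citet{CYHY} obtain this rate without logarithms after a warm-up stage. \citet{PY} approximate second-order information by finite differences, as our upper bound does, and establish the optimal rate $\epsilon^{-4-2/p}$ under $p$th-order smoothness in $y$.

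\paragraph{Lower bounds in high dimension.}
The single-level rates $\epsilon^{-2}$ and $\epsilon^{-4}$ were shown to be optimal by \citet{Carmon} and \citet{Arjevani}. We use the latter's device of revealing a term only with small probability. For bilevel problems, \citet{Kwon24} proved an $\epsilon^{-6}$ bound for an oracle that is only locally reliable, and \citet{CJZ} studied the dependence on $\kappa$. From \citet{GWY} we take the oracle model, the quadratic block that produces $z^*(x)=\kappa x$, and the compensated cutoff block, which we iterate over many scales.

The closest result is that of \citet{Zhang26}, who first obtained the exponent $11$. In our normalization they prove, for $1/\kappa\le\rho\le\kappa$ and up to logarithms, the dimension-free rate
\[
\rho\kappa^{7/2}\Delta\epsilon^{-2}+\kappa^4\sigma_f^2\Delta\epsilon^{-4}+\rho^3\kappa^{11}\sigma_g^2\Delta\epsilon^{-6},
\]
where $\sigma_f^2$ and $\sigma_g^2$ are the two variances. They also use a hierarchy of scales and store the gap in an outer part of the instance. Their hierarchy consists of high-dimensional chains joined by a partial Legendre transform. They leave open the logarithmic factors and larger values of $\rho$. We resolve both points for the $\epsilon^{-6}$ term. We do not improve their first two terms, and Theorem~\ref{thm:upper} shows that their $\kappa^{7/2}$ drops to $\kappa^3$ in fixed dimension.

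\paragraph{Lower bounds in low dimension.}
On the unit cube, gradient descent can be beaten in every fixed dimension \citep{Vavasis,BM}. On the real line it is optimal among deterministic gradient-only methods, but randomization or function values help \citep{CBS}. For unconstrained problems, \citet{HZ} proved the rate $\Theta(1/\epsilon)$ for $d=2$ and asked about fixed $d\ge3$. Hiding a descending path in a background that flows back to its start is a classical idea \citep{Aldous,Vavasis,HZ}, and a clock coordinate was used for local search by \citet{SZhang}. We have not seen the recursive rooms used here in earlier work.

\paragraph{Notation.}
Norms are Euclidean or operator norms, $D^j$ is the $j$th derivative, and $\Ball(o,r)$ is a closed ball. The positive constants $c,C$ may change from line to line. They depend only on the three numbers $(m,\beta,\nu)$ introduced in Section~\ref{sec:construction}, and so are universal in every application.

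\section{Problem Setup}

\subsection{Function Class}

\begin{definition}\label{def:class}
For $\kappa\ge2$ and $\rho,\Delta>0$, let $\mathcal F(\kappa,\rho,\Delta)$ consist of the pairs $f,g:\R^{d_x}\times\R^{d_y}\to\R$ such that:
\begin{enumerate}[itemsep=0pt]
\item $\nabla f$ and $\nabla g$ are $2$-Lipschitz, and $\norm{\nabla_yf}\le2$;
\item $g(x,\cdot)$ is $(2\kappa)^{-1}$-strongly convex, and $\nabla^2g$ is $\rho$-Lipschitz;
\item $\Phi(0)-\inf\Phi\le\Delta$, and $y^*(0)=0$.
\end{enumerate}
\end{definition}

This is the class of \citet{GWY} with $L_f=L_g=C_f=2$, together with the initialization $y^*(0)=0$. That condition only strengthens a lower bound. In the upper bound it plays the role of a warm start. The intrinsic condition number of a pair is
$\kappa_y=\sup\norm{\nabla^2_{yy}g}/\inf\lambda_{\min}(\nabla^2_{yy}g)$.

\subsection{Algorithm Class and Oracle Model}

A randomized adaptive algorithm chooses each query $(x,y)$, and finally an output $\widehat x$, as a measurable function of a private seed and all earlier responses. A stochastic first-order oracle ($\mathcal{SFO}$) uses fresh randomness at each call and returns estimates of $\nabla f(x,y)$ and $\nabla g(x,y)$. Conditionally on the past, each estimate is unbiased and has mean squared error at most $\sigma^2$.

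\subsection{Worst-Case Oracle Complexity}

Let $\operatorname{Compl}_\epsilon$ be the least $N$ for which some algorithm making $N$ calls achieves $\E\norm{\nabla\Phi(\widehat x)}\le\epsilon$ for every pair in $\mathcal F(\kappa,\rho,\Delta)$ and every $\mathcal{SFO}$. The dimensions $d_x,d_y$ are fixed in advance. We compare this quantity with
\begin{equation}\label{eq:rate}
\sN:=\frac{\rho\kappa^3\Delta}{\epsilon^2}\max\Bigl\{1,\frac{\sigma^2\rho^2\kappa^8}{\epsilon^4}\Bigr\}.
\end{equation}

\section{Lower Bound in Fixed Dimension}

We first build a random single-level function $F$ and then realize it as a hyper-objective. All proofs are in the appendices.

\subsection{Main Result}

\begin{theorem}\label{thm:main}
There are universal constants $c_{\rm LB},c_\epsilon>0$ such that the following holds. Let $d_x\ge51$, $d_y\ge53$, $\kappa\ge2$, $\rho\ge1/\kappa$, $\Delta>0$, $\sigma\ge0$, and
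\begin{equation}\label{eq:range}
0<\epsilon\le c_\epsilon(1+\rho)^{-1/3}\min\{1,\sqrt\Delta\}.
\end{equation}
For every randomized adaptive algorithm making $N\le c_{\rm LB}\sN$ calls, there are a pair in $\mathcal F(\kappa,\rho,\Delta)$ with $\kappa\le\kappa_y\le2\kappa$ and an $\mathcal{SFO}$ for which
\[
\Prob\bigl(\norm{\nabla\Phi(\widehat x)}\ge2\epsilon\bigr)\ge\tfrac34,
\qquad\text{and hence}\qquad
\E\norm{\nabla\Phi(\widehat x)}\ge\tfrac32\epsilon .
\]
\end{theorem}

For $\rho=1$, the noise-dominated term is $\Omega(\Delta\sigma^2\kappa_y^{11}\epsilon^{-6})$. The bound is sharp at every noise level, including $\sigma=0$.

\begin{theorem}\label{thm:upper}
Let $d_x,d_y\ge1$, $\kappa\ge2$, $\rho\ge1/\kappa$, $\sigma\ge0$ and $0<\epsilon\le\min\{1,\sqrt\Delta\}$. Then $\operatorname{Compl}_\epsilon\le Cd_y^{9/2}\sN$. In particular, under the hypotheses of Theorem~\ref{thm:main}, $\operatorname{Compl}_\epsilon=\Theta(\sN)$ for each fixed $d_y$.
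\end{theorem}

The function $F$ also gives single-level bounds. They match gradient descent and stochastic gradient descent \citep{GL}. Part (i) answers the unconstrained case of the question of \citet{HZ} for all $d\ge10$.

\begin{theorem}\label{thm:single}
Let $0<\epsilon\le c\sqrt{L\Delta}$. Consider functions $\varphi:\R^d\to\R$ with $L$-Lipschitz gradient and $\varphi(0)-\inf\varphi\le\Delta$. A randomized algorithm that guarantees $\E\norm{\nabla\varphi(\widehat x)}\le\epsilon$ needs
\begin{enumerate}[label=(\roman*),itemsep=0pt]
\item $\Omega(L\Delta\epsilon^{-2})$ exact value and gradient queries, if $d\ge10$;
\item $\Omega(L\Delta\epsilon^{-2}\max\{1,\sigma^2\epsilon^{-2}\})$ unbiased gradient queries of variance at most $\sigma^2$, if $d\ge18$.
\end{enumerate}
\end{theorem}

\subsection{Hard Instance Construction}\label{sec:construction}

The function $F$ is defined at points $(t,u)\in\R\times\R^m$. We call $t$ the time.

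\subsubsection{Scales and Blocks}

Fix an integer $m\ge2$ and real numbers $\beta>1$ and $\nu$ with $\beta^3<\nu<2$. Starting from a large integer $R_{-2}$, define radii
\[
R_{k+1}=\lceil R_k^{\beta-1}\rceil R_k .
\]
Define durations by $T_0=R_{-2}^\nu$ and
\[
T_k=n_k\bigl(T_{k-1}+(m+1)R_k\bigr)+3R_k+R_{k+1},\qquad k\ge1,
\]
where $n_k$ is the largest integer for which $T_k\le R_{k-2}^\nu$. Put $\ell_k=n_1\cdots n_k$, with $\ell_0=1$. Let $J_{-1}=1$ and $J_k=\lfloor R_{k+1}/(16mR_k)\rfloor$ for $k\ge0$, and set
\[
\cG_k=8R_k\{0,\dots,J_k-1\}^m,\qquad M_k=J_k^{m-1}.
\]
The grid $\cG_k$ lies in the cube $[0,R_{k+1}/(2m)]^m\subset\Ball(0,R_{k+1}/2)$.

\begin{lemma}\label{lem:scales}
The integer $R_{-2}$ can be fixed, depending only on $(m,\beta,\nu)$, so that for all $k\ge0$:
\begin{enumerate}[label=(\alph*),itemsep=0pt]
\item $\frac12R_{k-2}^\nu\le T_k\le R_{k-2}^\nu$, \ $n_{k+1}\ge2$, \ $J_k\ge18$, \ and $R_{k-1}\ge4R_{k-2}$;
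\item $(m+4)R_{k+1}\le T_k/4$;
\item $(2+6T_{k+1}/R_{k+1})R_{k-1}\le T_k$;
\item $T_k/2\le\ell_kT_0\le T_k$ and $n_{k+1}T_k\ge T_{k+1}/2$;
\item $M_{k-1}\ge cR_{k-1}^{(m-1)(\beta-1)}$.
\end{enumerate}
\end{lemma}

A \emph{block of level $k$} is a half-open time interval of length $T_k$ with a center $o\in\R^m$. A block of level $0$ is a \emph{leaf}. It consists of one phase and carries the dummy \emph{exit secret} $0\in\cG_{-1}$.

A block of level $k\ge1$ carries $n=n_k$ \emph{secrets} $\omega_1,\dots,\omega_n\in\cG_{k-1}$, of which $\omega_n$ is its exit secret. Its \emph{sites} are $o_0=o$ and $o_i=o+\omega_i$. Its interval is divided, in order, into the half-open pieces
\[
\text{split},\ \text{shrink},\
\bigl(\text{child }i,\ \text{transit }(i,1),\dots,\text{transit }(i,m),\ \text{open }i\bigr)_{i=1}^{n},\
\text{drain},\ \text{merge}.
\]
Child $i$ is a block of level $k-1$ centered at $o_{i-1}$. We write $\varpi_i\in\cG_{k-2}$ for its exit secret. The other pieces are \emph{phases}. The drain has length $R_{k+1}$, and every other phase has length $R_k$.

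Given $X\ge2T_0$, choose $K\ge1$ with $T_{K-1}\le X/2<T_K$. The \emph{root} is a block of level $K$ with center $0$ and starting time $0$, with two changes. It has no drain, and it has only $n=\min\{n_K,\lfloor X/(2T_{K-1})\rfloor\}$ children. Let $T$ be its length, $\ell_\star=n\ell_{K-1}$ its number of leaves, and $\omega_\star$ its exit secret. By Lemma~\ref{lem:scales}, $T\le2nT_{K-1}$ and $nT_{K-1}\ge X/4$. Therefore
\begin{equation}\label{eq:root}
T\le\min\{X,T_K\},\qquad \ell_\star\ge\frac{X}{8T_0},\qquad R_K\ge T_K^{1/\nu}\ge(X/2)^{1/\nu}.
\end{equation}
The time intervals do not depend on the secrets.

\subsubsection{Nested Wells}

Let $S(s)=140\int_0^sr^3(1-r)^3\,dr$ on $[0,1]$, extended by $0$ on the left and by $1$ on the right. It is $C^3$ and $0\le S'\le3$. Since $S'$ increases on $[0,\frac12]$ and is symmetric about $\frac12$,
\begin{equation}\label{eq:S}
S'\ge2\min\{S,1-S\}.
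\end{equation}
The \emph{well} $\phi(o,r)$ is the function $u\mapsto1-S(\norm{u-o}/r-1)$. It equals one on $\Ball(o,r)$ and vanishes outside $\Ball(o,2r)$.

In a phase $[a,a')$, put $\lambda=S((t-a)/(a'-a))$ and write $[Y\to Y']$ for $(1-\lambda)Y+\lambda Y'$. Let $o_i^{(j)}$ have the first $j$ coordinates of $o_i$ and the last $m-j$ coordinates of $o_{i-1}$. During a block of level $k\ge1$, define shapes $\Theta_{k-1}(t,\cdot)$ and $\Theta_k(t,\cdot)$ as follows.
\[
\begin{array}{lll}
\toprule
\text{piece}&\Theta_{k-1}&\Theta_k\\
\midrule
\text{split}&\phi(o,R_k)&\phi(o,R_k)\\
\text{shrink}&\phi(o,[R_k\to R_{k-1}])&\phi(o,R_k)\\
\text{child }i&\text{defined by the child}&\phi(o,R_k)\\
\text{transit }(i,j)&\phi(\varpi_i+[o_i^{(j-1)}\to o_i^{(j)}],R_{k-2})&\phi(o,R_k)\\
\text{open }i&\phi(o_i+[\varpi_i\to0],[R_{k-2}\to R_{k-1}])&\phi(o,R_k)\\
\text{drain}&\phi(o_n,R_{k-1})&[\phi(o,R_k)\to\phi(o_n,R_{k-1})]\\
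\text{merge}&\phi(o_n,R_{k-1})&\phi(o_n,R_{k-1})\\
\bottomrule
\end{array}
\]
During a leaf, $\Theta_0=\phi(o,[R_0\to R_{-1}])$. The last column is not used for the root. Outside the blocks of level $k+1$, set $\Theta_k=0$.

The location of the grids and the inequality $R_{k+1}\ge4R_k$ give three facts about a block of level $k$.
\begin{enumerate}[label=(G\arabic*),itemsep=0pt,leftmargin=3em]
\item Its center lies in $8R_k\mathbb Z^m$, and $\Ball(o_i,2R_{k-1})\subset\Ball(o,R_k)$ for every site.
\item During a transit, $\Theta_{k-1}$ vanishes outside $\Ball(o,R_k)$. During open $i$, it vanishes outside $\Ball(o_i,2R_{k-1})$.
\item During the block, every $\Theta_j$ with $j\le k$ vanishes outside $\Ball(o,2R_k)$.
\end{enumerate}

On a block $[a,a')$ of level $k\ge1$, define the depth
\[
E_k(t)=2(t-a)\,S\Bigl(\frac{t-a}{R_k}\Bigr)S\Bigl(\frac{a'-t}{R_k}\Bigr).
\]
Set $E_k=0$ at all other times, and $E_0=0$. Between the split and the merge, $E_k=2(t-a)$. In particular $E_{k+1}\ge E_k\ge0$. Finally, let $P(u)=\int_0^{\norm u}S(s/R_K-1)\,ds$ and
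\begin{equation}\label{eq:F}
B=-t+2tS(t/R_K)+P(u),\qquad W_k=(E_{k+1}-E_k)\Theta_k,\qquad F=B-\sum_{k=0}^{K-1}W_k .
\end{equation}

Away from the wells, $F$ increases with $t>R_K$. At the bottom of the innermost well, it decreases with $t$ at unit rate. The well $\phi(o,R_k)$ is the room of a block. The inner well visits all the sites, and the room is then drained into it. The resulting narrow well carries the whole depth to the next room.

\subsubsection{Bilevel Objectives and Stochastic Oracle}

Take $(m,\beta,\nu)=(50,14/13,5/4)$, so that $F$ is defined on $\R^{51}$. Let $x\in\R^{51}$ and $y=(z,v,w)\in\R^{51}\times\R\times\R^{d_y-52}$. Any further coordinates of $x$ are ignored. For a small universal constant $c_1\in(0,1)$, put
\begin{equation}\label{eq:params}
\eta=\frac{32\epsilon}{c_1\rho\kappa^2},\qquad
\Delta_0=c_1\rho\kappa\eta^2,\qquad
X=\frac\Delta{\Delta_0},\qquad
\Lambda=\Bigl(\frac{c_1\kappa}{\epsilon}\Bigr)^4 .
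\end{equation}
Once $c_1$ is fixed, we take $c_\epsilon$ so small that \eqref{eq:range} implies
\begin{equation}\label{eq:small}
\epsilon\le c_1,\qquad \rho\epsilon^3\le c_1^4,\qquad X\ge2T_0\,\rho\kappa^3(1+\rho)^{2/3}\ge2T_0 .
\end{equation}
Call a level $k<K$ \emph{fine} if $R_{k-1}\le\Lambda$, and \emph{coarse} otherwise. Define
\[
b(z)=\Delta_0B(z/\eta),\qquad h_k(z)=-\Delta_0W_k(z/\eta),\qquad
\bar h_k=\sum_{j>k,\ j\text{ fine}}h_j,\qquad \eta_k=\eta R_{k-1}.
\]
Fix a smooth compactly supported $\psi$ with $\psi(r)=r$ on $[-1,1]$. For each fine level, set
\[
\cR_k(z,v)=\frac1\kappa\left[\frac12h_k(z)^2-h_k(z)\,\eta_k\,\psi\Bigl(\frac{v-\bar h_k(z)}{\eta_k}\Bigr)\right].
\]
The hard pair is
\begin{align}
f(x,y)&=v+b(z)+\sum_{k\text{ coarse}}h_k(\kappa x),\label{eq:f}\\
g(x,y)&=\frac{\norm z^2+v^2}{2\kappa}-\langle x,z\rangle+\frac{\norm w^2}2+\sum_{k\text{ fine}}\cR_k(z,v).\label{eq:g}
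\end{align}
Given $p\in(0,1]$, let $p_k=\min\{1,4^kT_{k+1}^2p\}$. At each call the oracle draws independent uniform variables $\zeta,\xi\in[0,1]$. It multiplies the $k$th summand of \eqref{eq:f} by $\mathbf 1\{\zeta\le p_k\}/p_k$ and the $k$th summand of \eqref{eq:g} by $\mathbf 1\{\xi\le p_k\}/p_k$. It returns the gradients of the two resulting functions.

\subsection{Properties of the Hard Instance}\label{sec:properties}

The following lemmas hold for every value of the secrets. The first two hold for every admissible $(m,\beta,\nu)$.

\begin{lemma}\label{lem:derivatives}
Each $W_k$ is $C^3$, and for $0\le j\le3$,
\[
\norm{D^jW_k}\le CT_{k+1}R_{k-1}^{-j}\le CR_{k-1}^{\nu-j}.
\]
Moreover, $\norm{\nabla B}\le C$ and $\norm{\nabla^2B}\le C/R_K$. Consequently $\norm{\nabla^2F}\le C$.
\end{lemma}

\begin{lemma}\label{lem:gradient}
We have $F(0)-\inf F\le X$. If $\norm{u-\omega_\star}>2R_{K-1}$, then $\norm{\nabla F(t,u)}\ge1/16$ for every $t\in\R$.
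\end{lemma}

\begin{lemma}\label{lem:class}
If $c_1$ is small enough, then $(f,g)\in\mathcal F(\kappa,\rho,\Delta)$ and $\kappa\le\kappa_y\le2\kappa$. Moreover,
\[
\Phi(x)=\Delta_0F(\kappa x/\eta),\qquad \nabla\Phi(x)=32\epsilon\,\nabla F(\kappa x/\eta).
\]
\end{lemma}

\begin{lemma}\label{lem:variance}
Let $\tau=\Delta_0/\kappa$. Both gradient estimates are unbiased. Their variance is zero if $p=1$, and is always at most $C_{\rm var}\tau^2/p$ for a universal constant $C_{\rm var}$.
\end{lemma}

\begin{remark}
If $\rho\Delta\epsilon^2\le c_1^3\kappa$, then $R_{K-2}\le T_{K-1}\le X\le\Lambda$, so every level is fine. In that range Theorem~\ref{thm:main} holds even when $\nabla f$ is returned exactly.
\end{remark}

\subsection{Parameter Choice}

Take $p=\min\{1,C_{\rm var}\tau^2/\sigma^2\}$, with $p=1$ if $\sigma=0$. By Lemma~\ref{lem:variance}, the oracle is an $\mathcal{SFO}$. From \eqref{eq:params},
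\begin{equation}\label{eq:Xp}
X=\frac{c_1\rho\kappa^3\Delta}{1024\,\epsilon^2},\qquad
\tau=\frac{1024\,\epsilon^2}{c_1\rho\kappa^4},\qquad\text{so that}\qquad
\frac Xp\ge c\,\sN .
\end{equation}
It remains to show that order $X/p$ calls are necessary.

\subsection{Lower Bound on Oracle Calls}

Let $0<p_0\le p_1\le\dots\le1$ be arbitrary. At a query $(t,u)$, the \emph{level oracle} draws a fresh uniform $\zeta\in[0,1]$. It returns $\zeta$ together with $W_k(t,u)$ and $\nabla W_k(t,u)$ for every $k$ with $\zeta\le p_k$.

\begin{proposition}\label{prop:search}
Let $(m,\beta,\nu)$ be admissible, and draw all secrets independently and uniformly from their grids. Suppose that a randomized algorithm makes $N$ calls to the level oracle, where
\[
N\le\frac X{256\,\Sigma},\qquad \Sigma:=\sum_{k\ge0}\frac{p_kT_{k+1}}{M_{k-1}} .
\]
Then its output $(\widehat t,\widehat u)$ satisfies $\norm{\nabla F(\widehat t,\widehat u)}\ge1/16$ with probability at least $3/4$.
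\end{proposition}

Each query turns out to test at most one unknown secret. A secret in $\cG_{k-1}$ is tested with probability at most $p_k$. The test succeeds with probability about $1/M_{k-1}$, and a success skips at most one block of level $k+1$. The sum $\Sigma$ therefore controls the expected progress per call. For the bilevel instance, $\Sigma=O(p)$.

\section{Conclusion and Future Work}

The complexity of stochastic first-order NC-SC bilevel optimization is $\Theta(\sN)$ in every fixed dimension with $d_x\ge51$ and $d_y\ge53$. Thus $\kappa_y^{11}\epsilon^{-6}$ is a lower bound without logarithmic loss, and it does not rely on a growing dimension.

We have not found the smallest dimension in which these rates hold. For exact single-level minimization, the rate $\epsilon^{-2}$ fails for $d\le2$ and holds for $d\ge10$, which leaves $3\le d\le9$. Our universal constants are very poor, and the factor $d_y^{9/2}$ has not been optimized. The nearly quadratic regime $\rho<1/\kappa$ is not covered.

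\section*{AI Disclosure}
This paper, including its proofs, was written by an AI model. The arguments have not been formally verified.

\appendix

\section{Proof of Lemma~\ref{lem:scales}}

\begin{proof}
We have $R_k^\beta\le R_{k+1}\le2R_k^\beta$. Hence $R_{k+1}\le16R_{k-2}^{\beta^3}$ and $R_k\ge R_{-2}^{\beta^{k+2}}$. In particular, for each $a>0$, the sum $\sum_kR_k^{-a}$ tends to zero as $R_{-2}\to\infty$.

For $k\ge1$ we have $T_{k-1}\le R_{k-3}^\nu\le R_{k-2}^{\nu/\beta}$. Since $\beta^3<\nu$, a large $R_{-2}$ gives
\[
T_{k-1}+(m+4)R_{k+1}\le\tfrac14R_{k-2}^\nu .
\]
The maximality of $n_k$ then yields $n_k\ge2$ and $T_k\ge\frac12R_{k-2}^\nu$. The rest of (a), and (e), follow from $R_{k+1}/R_k\ge R_k^{\beta-1}$.

Next, $R_{k+1}/T_k\le32R_{k-2}^{\beta^3-\nu}$. We may therefore assume that
\[
\sum_{k\ge0}(m+4)R_{k+1}/T_k\le\tfrac14,
\]
which implies (b). For $k\ge1$,
\[
0\le1-\frac{n_kT_{k-1}}{T_k}\le\frac{(m+1)R_k}{T_{k-1}}+\frac{4R_{k+1}}{T_k}.
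\]
The right-hand sides sum to at most $\frac12$, and (d) follows.

In (c), the left side is at most $8R_{k-1}^{1+\nu-\beta^2}$ and the right side is at least $\frac18R_{k-1}^{\nu/\beta}$. The inequality $1+\nu-\beta^2<\nu/\beta$ is equivalent to $\nu<\beta(\beta+1)$, which holds because $\nu<2$. So (c) holds for large $R_{-2}$.
\end{proof}

\section{Proofs for Section~\ref{sec:properties}}

\subsection{Proof of Lemma~\ref{lem:derivatives}}

\begin{proof}
The formulas for $\Theta_k$ agree at the common endpoint of consecutive pieces, and the first three derivatives of $S$ vanish at $0$ and $1$. So $\Theta_k$ is $C^3$ on each block of level $k+1$. The factor $E_{k+1}-E_k$ vanishes with three derivatives at both ends of that block. Hence $W_k$ is $C^3$.

Consider a well $\phi(\gamma(t),r(t))$ that occurs in $\Theta_k$. Its radius lies in $[R_{k-1},R_{k+1}]$. When its center or radius moves, it changes by at most $R_{k+1}$ over a phase of length at least $R_{k+1}$. For a leaf this uses $T_0\ge R_1$. Thus $\norm{\gamma^{(j)}}+|r^{(j)}|\le Cr^{1-j}$ for $1\le j\le3$.

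On the support we have $\norm{u-\gamma}\le2r$, so the $j$th derivative of $(u-\gamma)/r$ in $(t,u)$ is $O(r^{-j})$. The well is a fixed compactly supported $C^3$ function of this quantity. The mixing weight in a drain has $j$th derivative $O(R_{k+1}^{-j})$. Therefore $\norm{D^j\Theta_k}\le CR_{k-1}^{-j}$.

Also $|E_{k+1}^{(j)}|+|E_k^{(j)}|\le CT_{k+1}R_k^{-j}$. The product rule and Lemma~\ref{lem:scales}(a) give the bound on $W_k$. The bounds on $B$ follow by direct differentiation, since $P$ vanishes on $\Ball(0,R_K)$. Finally, $\sum_kR_{k-1}^{\nu-2}<\infty$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:gradient}}

\begin{proof}
\emph{Step 1: the gap.}
Since $0\le\Theta_k\le1$, we have $\sum_kW_k\le E_K$. So $F\ge B-E_K\ge-t\ge-X$ for $t\in[0,T]$. At other times $F=B\ge0$. Also $F(0)=0$.

\emph{Step 2: the two ends.}
For $t\notin[0,T]$ we have $|\partial_tF|=1$. In the split of the root, with $\phi=\phi(0,R_K)$,
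\[
F=-t+E_K(1-\phi)+P,\qquad 0\le E_K'\le8,\qquad\norm{\nabla P}=1-\phi .
\]
Both $\nabla P$ and $-\nabla\phi$ point radially outward, so $\norm{\nabla_uF}\ge1-\phi$. If $1-\phi\le1/16$, then $\partial_tF\le-1/2$. In either case $\norm{\nabla F}\ge1/16$. In the merge of the root, $\partial_tF=1$ outside $\Ball(\omega_\star,2R_{K-1})$.

\emph{Step 3: reduction to one moving well.}
By continuity, it remains to treat a time $t$ in the interior of any other phase. Suppose that this phase belongs to a block of level $k$ with center $o$. Then $\partial_tB=1$, and $W_j=0$ for $j<k-1$.

For $k<j<K$, the time $t$ lies in a child of a block of level $j$. So $E_{j+1}-E_j$ and $\Theta_j$ are locally independent of time. By (G1), $\Theta_j=1$ on $\Ball(o,2R_k)$. If $k<K$, then also $P=0$ on this ball. Hence, up to a function of $u$ alone that is constant on $\Ball(o,2R_k)$,
\[
F=t+Q-V_*\phi_* .
\]
Here $\phi_*=\phi(\gamma,r)$ is $\Theta_{k-1}$, or $\Theta_0$ in a leaf. The other quantities, and an auxiliary $A\ge1$, are
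\[
\begin{array}{llll}
\toprule
\text{phase}&Q&V_*&A\\
\midrule
\text{leaf, split, merge}&0&E_{k+1}&1\\
\text{shrink, transit, open}&-V\phi(o,R_k),\text{ or }P\text{ for the root}&E_k&1\\
\text{drain}&-(1-\lambda)V\phi(o,R_k)&E_k+\lambda V&1+\lambda'V\\
\bottomrule
\end{array}
\]
In the last two rows, $V=E_{k+1}-E_k\in[0,2T_{k+1}]$ is constant in time. Every row satisfies
\begin{equation}\label{eq:three}
V_*'=A+1,\qquad V_*\ge(A+1)r,\qquad\norm{\gamma'}+2|r'|\le6 .
\end{equation}
The first relation is immediate. For the second, the first two rows have $V_*\ge2R_k\ge2r$. In a drain we have $V_*\ge T_k$, $r=R_{k-1}$ and $A+1\le2+6T_{k+1}/R_{k+1}$, so Lemma~\ref{lem:scales}(c) applies. The third holds because $\lambda'\le3/R_k$ and, within one phase, the displacement of $\gamma$ plus twice the change in $r$ is at most $2R_k$.

\emph{Step 4: the gradient bound.}
Where $\phi_*=0$, we have $\partial_tF=1+\partial_tQ\ge1$. Suppose that $\phi_*>0$. Then $1+\partial_tQ=A$, by (G1) in the case of a drain. By (G1) and (G2), $\nabla_uQ=0$ except in a shrink. In a shrink, both $\nabla_uQ$ and $-\nabla_u\phi_*$ are nonnegative multiples of $u-o$. Therefore
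\[
\norm{\nabla_uF}\ge V_*\norm{\nabla_u\phi_*},\qquad
\partial_tF=A-(A+1)\phi_*-V_*\partial_t\phi_* .
\]
Moreover, $\partial_t\phi_*=-\langle\gamma'+r'(u-\gamma)/r,\nabla_u\phi_*\rangle$. So \eqref{eq:three} gives $|V_*\partial_t\phi_*|\le6\norm{\nabla_uF}$.

Assume that $\norm{\nabla_uF}\le1/16$, since otherwise we are done. By \eqref{eq:S} and \eqref{eq:three},
\[
2(A+1)\min\{\phi_*,1-\phi_*\}\le V_*\norm{\nabla_u\phi_*}\le\tfrac1{16}.
\]
Thus $A-(A+1)\phi_*$ is within $1/32$ of either $A$ or $-1$. It follows that $|\partial_tF|\ge1-\frac1{32}-\frac6{16}>\frac1{16}$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:class}}

\begin{proof}
In this proof the constants $C$ do not depend on $c_1$. We use the identities $\Delta_0/\eta=32\epsilon/\kappa$ and $\Delta_0/\eta^2=c_1\rho\kappa$.

\emph{Step 1: the fine terms.}
Put $\theta_k=\Delta_0T_{k+1}/\eta_k$. Lemma~\ref{lem:derivatives} gives $\norm{D^jh_k}\le C\theta_k\eta_k^{1-j}$ for $0\le j\le3$. Since $\theta_k\le32(\epsilon/\kappa)R_{k-1}^{1/4}$ and the radii grow at least geometrically,
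\[
\sum_{k\text{ fine}}\theta_k\le C(\epsilon/\kappa)\Lambda^{1/4}=Cc_1 .
\]
Take $c_1$ so small that this sum is at most one. The widths $\eta_k$ increase, so $\norm{D^j\bar h_k}\le C\eta_k^{1-j}$ for $1\le j\le3$. By the chain rule, $\eta_k\psi((v-\bar h_k)/\eta_k)$ has $j$th derivative $O(\eta_k^{1-j})$ for $0\le j\le3$. The product rule now gives
\begin{equation}\label{eq:Rk}
\norm{D^j\cR_k}\le\frac C\kappa\,\theta_k\eta_k^{2-j},\qquad1\le j\le3 .
\end{equation}
Summing over the fine levels, for small $c_1$,
\[
\sum_k\norm{D^2\cR_k}\le\frac{Cc_1}\kappa\le\frac1{2\kappa},\qquad
\sum_k\norm{D^3\cR_k}\le Cc_1\rho\sum_k\frac{T_{k+1}}{R_{k-1}^2}\le\rho .
\]

\emph{Step 2: the lower-level objective.}
The quadratic part of $g$ has Hessian norm at most $1+1/\kappa$. So $\nabla g$ is $2$-Lipschitz and $\nabla^2g$ is $\rho$-Lipschitz. The Hessian in $(z,v)$ has eigenvalues in $[1/(2\kappa),3/(2\kappa)]$, and it equals $I/\kappa$ at $z=0$. The Hessian in $w$ is $I$. This proves the strong convexity and $\kappa\le\kappa_y\le2\kappa$.

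\emph{Step 3: the lower-level solution.}
Let $h=\sum_{k\text{ fine}}h_k$. On the graph $v=h(z)$, every fine $k$ satisfies
\[
|v-\bar h_k(z)|\le\sum_{j\le k}|h_j(z)|\le Cc_1\eta_k<\eta_k .
\]
So near this graph every cutoff is in its linear range, and
\[
2\kappa\cR_k=(v-\bar h_k-h_k)^2-(v-\bar h_k)^2 .
\]
The sum over $k$ telescopes. Near the graph,
\[
g=\frac{\norm z^2}{2\kappa}-\langle x,z\rangle+\frac{(v-h(z))^2}{2\kappa}+\frac{\norm w^2}2 .
\]
Hence $(\kappa x,h(\kappa x),0)$ is a critical point of the strongly convex function $g(x,\cdot)$, and it equals $y^*(x)$. In particular $y^*(0)=0$. Substituting into \eqref{eq:f} gives $\Phi(x)=\Delta_0F(\kappa x/\eta)$ and the stated gradient. By Lemma~\ref{lem:gradient}, the gap is at most $\Delta_0X=\Delta$.

\emph{Step 4: the upper-level objective.}
We have $\norm{\nabla b}\le C\epsilon/\kappa\le Cc_1$, so $\norm{\nabla_yf}\le2$ for small $c_1$. By \eqref{eq:root} and \eqref{eq:small},
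\[
R_K\ge\bigl(\rho\kappa^3(1+\rho)^{2/3}\bigr)^{4/5}\ge\rho\kappa .
\]
Thus $\norm{\nabla^2b}\le Cc_1\rho\kappa/R_K\le Cc_1$. Also by \eqref{eq:small},
\begin{equation}\label{eq:Lambda}
\Lambda\ge\rho\kappa^4/\epsilon .
\end{equation}
The Hessian in $x$ of the coarse sum therefore has norm at most
\[
Cc_1\rho\kappa^3\sum_{k\text{ coarse}}R_{k-1}^{-3/4}
\le Cc_1\rho\kappa^3\Lambda^{-3/4}\le Cc_1(\rho\epsilon^3)^{1/4}\le Cc_1 .
\]
So $\nabla f$ is $2$-Lipschitz for small $c_1$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:variance}}

\begin{proof}
Each random weight has mean one, which gives unbiasedness. For a fine level, \eqref{eq:Rk} gives $\norm{\nabla\cR_k}\le C\tau T_{k+1}$. For a coarse level, Lemma~\ref{lem:derivatives}, \eqref{eq:Lambda} and \eqref{eq:Xp} give
\[
\norm{\nabla_x[h_k(\kappa x)]}\le C\epsilon T_{k+1}/\Lambda\le C\tau T_{k+1}.
\]
By Minkowski's inequality, the root mean squared error of either estimate is at most
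\[
C\tau\sum_kT_{k+1}\sqrt{(1-p_k)/p_k}.
\]
Terms with $p_k=1$ vanish, and all terms do if $p=1$. Each remaining term of the sum is at most $2^{-k}p^{-1/2}$.
\end{proof}

\section{Proof of Proposition~\ref{prop:search}}

\begin{proof}
We introduce a referee who gradually reveals the secrets. Every oracle response will be a function of the query and the referee's record.

\emph{Step 1: the order of the secrets.}
Number the leaves $1,\dots,\ell_\star$ in order of time. The \emph{index} of the secret $\omega_i$ of a block is the number of the last leaf in child $i$. The index of a leaf's dummy secret is the number of that leaf. Thus $\omega_i$ and $\varpi_i$ have the same index, and $\omega_\star$ has index $\ell_\star$. In \emph{state} $s$, exactly the secrets of index at most $s$ have been revealed. The initial state is $0$.

The formulas for the shapes at time $t$ involve $\omega_i$ or $\varpi_i$ only if child $i$ has ended by time $t$. Since each $W_k$ is $C^1$, its value and gradient can be computed from the formula for the half-open piece containing $t$. So in state $s$ the response is determined by revealed secrets if $s=\ell_\star$, if $t\notin[0,T)$, or if $t$ precedes the end of leaf $s+1$. Call such queries \emph{idle}.

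\emph{Step 2: every other query has one guard.}
Say that $u$ \emph{matches} $\omega\in\cG_l$ \emph{off coordinate $j$} if
\[
\operatorname{dist}\bigl(u_{j'}-\omega_{j'},\,8R_{l+1}\mathbb Z\bigr)\le2R_l\qquad\text{for all }j'\ne j .
\]
Distinct values of a grid coordinate are at distance at least $8R_l$ modulo $8R_{l+1}$. So, for given $u$ and $j$, at most $J_l$ grid points are matched. This is a fraction $1/M_l$ of $\cG_l$.

Consider a query $(t,u)$ that is not idle. Let $\alpha$ be the smallest block containing both leaf $s+1$ and the time $t$, and let $k\ge1$ be its level. Leaf $s+1$ lies in some child $i$ of $\alpha$, and $t$ comes after that child. The centers of $\alpha$ and its ancestors are determined by revealed secrets. Hence so is $W_{k'}(t,\cdot)$ for every $k'>k$. There are two cases.
\begin{enumerate}[label=(\roman*)]
\item The time $t$ lies in transit $(i',j)$ of $\alpha$, with $i'\ge i$. Only $W_{k-1}$ can depend on unrevealed secrets. The sites of $\alpha$ lie in $8R_{k-1}\mathbb Z^m$, and only coordinate $j$ is moving. So $W_{k-1}$ vanishes near $u$ throughout this phase unless $u$ matches $\varpi_{i'}$ off coordinate $j$. The \emph{guard} is $\varpi_{i'}$, and we put $l=k-2$.
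\item The time $t$ lies in open $i'$ or child $i'+1$ of $\alpha$, with $i'\ge i$, or in the drain or merge of $\alpha$, in which case put $i'=n$. Unrevealed secrets can enter only through the levels below $k$ and through the well $\phi(o_n,R_{k-1})$ in $\Theta_k$. By (G2) and (G3), these terms vanish outside $\Ball(o_{i'},2R_{k-1})$. By (G1), they vanish near $u$ unless $u$ matches $\omega_{i'}$ off coordinate $1$. The guard is $\omega_{i'}$, and we put $l=k-1$.
\end{enumerate}
In both cases the guard is an unrevealed secret in $\cG_l$. Which secret it is, and which coordinate is ignored, depend only on $s$ and $t$. The levels above $l+1$ are determined by revealed secrets. If $u$ does not match the guard, the entire response is determined by them. Finally, $\alpha$ has level at most $l+2$.

\emph{Step 3: the referee.}
The referee always records $\zeta$. If the query is idle or $\zeta>p_{l+1}$, nothing else happens. In the second case only levels above $l+1$ are returned, because the $p_k$ are nondecreasing.

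Otherwise the referee \emph{tests} the guard. If this guard has already failed at least $M_l/2$ tests, the test passes by force. If not, it passes exactly when $u$ matches the guard. The outcome is recorded. On a pass, the state moves to the last leaf of $\alpha$ and the newly revealed secrets are recorded. This reveals the guard and makes the query idle. By Step~2, the record determines the response in every case.

Condition on the algorithm's seed and on the record. The record fixes the revealed secrets. For each unrevealed secret, it says only that the secret avoids the sets matched in its own failed tests. These constraints have product form. So each unrevealed secret is uniform on the part of its grid that has not been excluded. Each failed test excludes at most a fraction $1/M_l$ of the grid.

\emph{Step 4: expected progress.}
An unforced test of a guard in $\cG_l$ passes with conditional probability at most $2/M_l$. A forced pass is preceded by at least $M_l/2$ failed tests of the same guard, and each guard passes at most once. The expected number of tests of guards in $\cG_l$ is at most $Np_{l+1}$. So the expected number of their passes is at most $4Np_{l+1}/M_l$.

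Each such pass increases the state by at most $\ell_{l+2}\le T_{l+2}/T_0$. Let $s_N$ be the final state. Summing over $l\ge-1$ and using \eqref{eq:root} and Markov's inequality,
\[
\E s_N\le\frac{4N\Sigma}{T_0},\qquad
\Prob(s_N=\ell_\star)\le\frac{32N\Sigma}X\le\frac18 .
\]

\emph{Step 5: the output.}
If $s_N<\ell_\star$, then $\omega_\star$ is unrevealed. It has failed at most $\lceil M/2\rceil$ tests, where $M=M_{K-1}\ge18$. The output is determined by the seed and the record. So the conditional probability that $\widehat u$ matches $\omega_\star$ off coordinate $1$ is at most $1/(M/2-1)\le1/8$.

With probability at least $3/4$ there is therefore no match. In that event $\norm{\widehat u-\omega_\star}>2R_{K-1}$, and Lemma~\ref{lem:gradient} applies.
\end{proof}

\section{Proofs of Theorems~\ref{thm:main} and~\ref{thm:single}}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Use the pair \eqref{eq:f}--\eqref{eq:g} with random secrets. By Lemmas~\ref{lem:class} and~\ref{lem:variance}, every realization is admissible.

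One bilevel call can be simulated by two calls to the level oracle, at $\kappa x/\eta$ and at $z/\eta$. Indeed, $b$ does not depend on the secrets. The first call supplies the sampled coarse terms. The gradient of $\cR_k$ requires only the values and gradients of $W_j$ at $z/\eta$ for $j\ge k$. The second call returns all of these whenever it returns level $k$.

By Lemma~\ref{lem:scales}(a) and (e),
\[
\Sigma\le p\sum_{k\ge0}\frac{4^kT_{k+1}^3}{M_{k-1}}
\le Cp\sum_{k\ge0}4^kR_{k-1}^{15/4-49/13}
=Cp\sum_{k\ge0}4^kR_{k-1}^{-1/52}\le Cp ,
\]
because the radii grow doubly exponentially. By \eqref{eq:Xp}, we can choose $c_{\rm LB}$ so that $N\le c_{\rm LB}\sN$ implies $2N\le X/(256\Sigma)$.

Apply Proposition~\ref{prop:search} to the simulated algorithm with output $\kappa\widehat x/\eta$. By Lemma~\ref{lem:class}, $\norm{\nabla\Phi(\widehat x)}\ge2\epsilon$ with probability at least $3/4$. This probability is an average over finitely many values of the secrets, so the same bound holds for at least one of them.
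\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:single}]
Take $\beta=5/4$ and $\nu=1.96$, and let $C_F$ be the bound on $\norm{\nabla^2F}$ from Lemma~\ref{lem:derivatives}. Put
\[
\eta=32C_F\epsilon/L,\qquad\Delta_0=32\epsilon\eta,\qquad X=\Delta/\Delta_0,\qquad\varphi(x)=\Delta_0F(x/\eta),
\]
ignoring any further coordinates. The assumption on $\epsilon$ gives $X\ge2T_0$. The function $\varphi$ has an $L$-Lipschitz gradient and gap at most $\Delta$, and $\nabla\varphi(x)=32\epsilon\nabla F(x/\eta)$. Also $X\ge cL\Delta/\epsilon^2$.

For (i), take $m=9$ and $p_k=1$. The level oracle then determines the value and gradient of $\varphi$, and $\Sigma\le C\sum_kR_{k-1}^{1.96-2}\le C$.

For (ii), take $m=17$ and $p_k=\min\{1,4^kR_{k-1}^{1.92}p\}$, and weight level $k$ by $\mathbf 1\{\zeta\le p_k\}/p_k$. That level contributes at most $C\epsilon R_{k-1}^{0.96}$ to the gradient. As in Lemma~\ref{lem:variance}, the variance is at most $\sigma^2$ for $p=\min\{1,C\epsilon^2/\sigma^2\}$. Moreover,
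\[
\Sigma\le Cp\sum_k4^kR_{k-1}^{1.92+1.96-4}\le Cp .
\]
In both cases Proposition~\ref{prop:search} and averaging finish the proof.
\end{proof}

\section{Proof of Theorem~\ref{thm:upper}}

\begin{proof}
Write $\sJ=\nabla^2_{xy}g$, $\sH=\nabla^2_{yy}g$ and $(a_x,a_y)=\nabla f$, evaluated at $(x,y^*(x))$. Implicit differentiation gives $\nabla\Phi=a_x-\sJ\sH^{-1}a_y$ and shows that $y^*$ is $4\kappa$-Lipschitz. Whenever $\widehat\sH\succeq(2\kappa)^{-1}I$ and $\norm{\widehat a_y}\le2$, the vector $G=\widehat a_x-\widehat\sJ\,\widehat\sH^{-1}\widehat a_y$ satisfies
\begin{equation}\label{eq:perturb}
\norm{G-\nabla\Phi}\le\norm{\widehat a_x-a_x}+4\kappa\norm{\widehat a_y-a_y}+4\kappa\norm{\widehat\sJ-\sJ}+16\kappa^2\norm{\widehat\sH-\sH}.
\end{equation}
Apply this to the exact data at a second point and use $\rho\kappa\ge1$. It shows that $\nabla\Phi$ is $C\rho\kappa^3$-Lipschitz.

\emph{Step 1: the method.}
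For a small universal $c_2\le1/84$, set
\[
\eta=\frac{c_2\epsilon}{\sqrt{d_y}\,\rho\kappa^2},\qquad
\gamma=\frac\eta{100\kappa},\qquad
n=\max\Bigl\{1,\Bigl\lceil\frac{(d_y+2)\sigma^2}{\rho^2\eta^4}\Bigr\rceil\Bigr\},\qquad
Q=\Bigl\lceil\frac{2\Delta}{\gamma\epsilon}\Bigr\rceil .
\]
Start at $(x_0,y_0)=(0,0)$. At $(x_i,y_i)$, use batches of $n$ calls to estimate $\nabla f$ there, and to estimate $\nabla g$ there and at the $d_y$ points obtained by adding $\eta$ to one coordinate of $y_i$. Let $\xi_i^2$ be the sum of the squared errors of these $d_y+2$ batch means. Conditionally on the past, $\E\xi_i^2\le\rho^2\eta^4$.

Forward differences of the estimates of $\nabla g$ give matrices $\widehat\sJ$ and $\widehat\sH$. Project $\widehat\sH$ in the Frobenius norm onto the symmetric matrices $\succeq(2\kappa)^{-1}I$. Project the estimate of $\nabla_yf$ onto $\Ball(0,2)$. Neither projection increases the error. Each column of differences has error at most $\rho\eta+2\xi_i/\eta$. So both matrices are within
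\[
\varrho_i=\sqrt{d_y}\,(\rho\eta+2\xi_i/\eta)
\]
of the true Hessian blocks at $(x_i,y_i)$.

Form $G_i$ as above, and let $\widehat r$ be the estimate of $\nabla_yg(x_i,y_i)$. Let $\Pi$ be the projection onto $\Ball(0,\eta)$. Update
\[
x_{i+1}=x_i-\gamma\frac{G_i}{\norm{G_i}},\qquad
y_{i+1}=\frac12\Bigl(y_i-\frac{\widehat r}2\Bigr)+\frac12\Bigl(y_i-\Pi(\widehat\sH^{-1}\widehat r)\Bigr),
\]
leaving $x_i$ unchanged if $G_i=0$. Output $x_i$ for a uniformly random $i\in\{0,\dots,Q-1\}$. The number of calls is $(d_y+1)nQ\le Cd_y^{9/2}\sN$.

\emph{Step 2: tracking the lower-level solution.}
Let $e_i=\norm{y_i-y^*(x_i)}$. Let $e^{\rm G}$ and $e^{\rm N}$ be the distances from $y^*(x_i)$ of the two points averaged in the update. The solution moves by at most $4\kappa\gamma=\eta/25$, so
\[
e_{i+1}\le\frac{e^{\rm G}+e^{\rm N}}2+\frac\eta{25},\qquad
e^{\rm G}\le\Bigl(1-\frac1{4\kappa}\Bigr)e_i+\frac{\xi_i}2,\qquad
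e^{\rm N}\le e_i+\eta .
\]
Suppose that $\eta<e_i\le8\kappa\eta$. With conditional probability at least $15/16$ we have $\xi_i\le4\rho\eta^2$. In that event
\[
\norm{\widehat\sH^{-1}\widehat r-(y_i-y^*(x_i))}
\le2\kappa\bigl[(\rho e_i+\varrho_i)e_i+\xi_i\bigr]
\le42\sqrt{d_y}\,\rho\kappa^2\eta\,e_i\le\frac{e_i}2 .
\]
Then $\Pi$ multiplies $\widehat\sH^{-1}\widehat r$ by a factor $\lambda\in[2\eta/(3e_i),1]$. Hence $e^{\rm N}\le(1-\lambda/2)e_i\le e_i-\eta/3$.

If instead $e_i>8\kappa\eta$, then $e^{\rm G}\le e_i-2\eta+\xi_i/2$.

In all cases, therefore, $e_{i+1}\le e_i+Z_i$ with $Z_i=Y_i+\xi_i/4+\eta/25$ and $|Y_i|\le\eta/2$. When $e_i>\eta$, we can choose $Y_i$ with conditional mean at most $-\eta/8$. Since $\rho\eta\le1/84$, conditionally on the past we have $\E Z_i^2\le\eta^2$ always, and $\E Z_i\le-\eta/20$ when $e_i>\eta$. Squaring gives
\[
\E e_{i+1}^2\le\E e_i^2-\frac\eta{10}\E e_i+3\eta^2 .
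\]
Since $e_0=0$, summation yields $Q^{-1}\sum_{i<Q}\E e_i\le30\eta$.

\emph{Step 3: descent.}
By \eqref{eq:perturb} and $\rho\kappa\ge1$,
\[
\norm{G_i-\nabla\Phi(x_i)}\le C\bigl(\kappa\xi_i+\kappa^2\varrho_i+\rho\kappa^2e_i\bigr).
\]
By Step~2, the expectation of the right side, averaged over $i<Q$, is at most $C\sqrt{d_y}\,\rho\kappa^2\eta=Cc_2\epsilon$. Smoothness of $\Phi$ gives
\[
\Phi(x_{i+1})\le\Phi(x_i)-\gamma\norm{\nabla\Phi(x_i)}+2\gamma\norm{G_i-\nabla\Phi(x_i)}+C\rho\kappa^3\gamma^2 .
\]
Summing and taking expectations,
\[
\frac1Q\sum_{i<Q}\E\norm{\nabla\Phi(x_i)}\le\frac\Delta{\gamma Q}+Cc_2\epsilon\le\epsilon
\]
when $c_2$ is small enough.
\end{proof}

\end{document}
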